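\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{subsection}
\newcommand{\sss}{\par\medskip\noindent\refstepcounter{equation}{\bfseries(\theequation)}\ }

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\cY}{\mathscr{Y}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Sk}{\mathrm{Sk}}
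\newcommand{\lct}{\mathrm{lct}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\mult}{\mathrm{mult}}

\begin{document}
\title[A Szpiro inequality for Calabi-Yau varieties]{Volumes of
Kontsevich-Soibelman skeleta and a Szpiro inequality for Calabi-Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach a real number, the moment, to the Kontsevich-Soibelman skeleton of a
polarized Calabi-Yau variety over $\C(\!(t)\!)$, and we bound it from below by
the volume of the skeleton. For a semistable family of Calabi-Yau varieties over
a projective curve, we prove that the sum of the moments of the degenerate fibers
is at most the degree of the Hodge bundle divided by the Gibbs stability
threshold of the polarization. Equality holds for elliptic curves. It follows
that the volumes of the skeleta are explicitly bounded in terms of the conductor
of the family and two invariants of the polarization. This extends Szpiro's
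discriminant-conductor inequality to Calabi-Yau varieties of any dimension. For
$K3$-surfaces, the constant in the inequality is absolute.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Skeleta of Calabi-Yau varieties}
A volume form on a Calabi-Yau variety $X$ over $\C(\!(t)\!)$ determines a weight
function on the Berkovich space of $X$. The locus where this function is minimal
is the Kontsevich-Soibelman skeleton $\Sk(X)$ \cite{KS,MN}. It is a polyhedron of
dimension at most $n=\dim X$, and for a maximal degeneration it plays the role of
the base of the Strominger-Yau-Zaslow fibration. Its topology has been studied in
detail; see for instance \cite{MN,NX}. This paper is about its size. The skeleton
has an integral piecewise affine structure, and hence a normalized
$n$-dimensional volume $\nu(X)$. If $X$ has a semistable model with trivial
canonical bundle, then $\nu(X)$ is the number of points at which $n+1$ components
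of the special fiber meet.

There is no local bound on $\nu(X)$, because a ramified base change of degree $d$
multiplies it by $d^n$. We will show that there is a global one.

\subsection{The work of Kodaira and Szpiro}
Let $f\colon\cX\to C$ be a semistable family of Calabi-Yau varieties over a
smooth projective complex curve of genus $g$. Let $S$ be the set of points with a
singular fiber, let $\nu_s$ be the volume of the skeleton at $s$, and put
$h=\deg f_*\omega_{\cX/C}$. For a non-isotrivial family of elliptic curves, the
skeleton at $s\in S$ is a circle whose length $\nu_s$ is the order of the minimal
discriminant, and
$$\sum_{s\in S}\nu_s=12h\leq 6\,(2g-2+|S|).$$
The equality is due to Kodaira, and the resulting bound on the discriminant is
Szpiro's inequality \cite{szpiro}. The inequality on the right is known in all
dimensions, in the form $h\leq\frac n2(2g-2+|S|)$ \cite{JZ,VZ}. The equality on
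the left comes from the modular form $\Delta$, for which there is no substitute
on a general moduli space of Calabi-Yau varieties.

\subsection{The volume inequality}
Our main result replaces Kodaira's formula by an inequality that holds in every
dimension. If $L$ is an ample line bundle on the generic fiber, then
$$\sum_{s\in S}\nu_s^{1/n}\ \leq\ \frac{c_n}{\alpha(L)\,(L^n)^{1/n}}\;h,
\qquad c_n=2\pi e^2\Bigl(1+\frac3n\Bigr)(n!)^{2/n},$$
where $\alpha(L)$ is the global log canonical threshold of $L$ (Theorem
\ref{thm-main}). The exponent $1/n$ cannot be increased. The right hand side is
at most a multiple of $2g-2+|S|$, so that we obtain a Szpiro inequality for
Calabi-Yau varieties. For $K3$-surfaces we can remove the dependence on $L$: the
sum of the square roots of the $\nu_s$ is at most an absolute constant times $h$,
whatever the degree and the Picard lattice (Theorem \ref{thm-K3}).

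\subsection{The moment of a skeleton}
The volume inequality is the combination of a local and a global statement. Both
concern an invariant $I(X,L)\geq0$ that we call the moment of the skeleton. Every
point of the skeleton defines a norm on $H^0(X,L^m)$, and the moment measures how
far these norms are from being proportional when $m$ is large.

The local statement is that $(\nu(X)(L^n))^{1/n}\leq c_nI(X,L)$ (Theorem
\ref{thm-local}). An estimate on each separate face of the skeleton would be much
too weak. We treat all faces at once by mapping the skeleton to $\R^n$ with $n+1$
randomly chosen theta functions, and by bounding the multiplicity of this map by
the degree of a field extension.

The global statement is that the sum of the moments is at most $h/\gamma(L)$,
where $\gamma(L)\geq\alpha(L)$ is Berman's Gibbs stability threshold (Theorem
\ref{thm-global}). This is sharp: for elliptic curves both sides are equal, by
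Kodaira's formula (Example \ref{ex-ell}). The role of $\Delta$ is taken by the
determinant section on a large fiber power of the family. The moments appear as
orders of vanishing of this section along vertical divisors that meet the small
diagonal.

\subsection{The relation with earlier work}
For principally polarized abelian varieties, de Jong and Shokrieh \cite{dJS}
express the height as the sum of a non-negative term and the tropical moments of
the skeleta. Their formula is the closest predecessor of Theorem
\ref{thm-global}, and the source of our terminology; its proof depends on the
group law. For Calabi-Yau families with only ordinary double points, the number
of singular points is related to the Hodge bundles by means of the BCOV invariant
in \cite{EFM}.

The use of determinants on fiber powers, and the self-improving argument in
Proposition \ref{prop-viehweg}, are due to Viehweg \cite{viehweg}. Codogni and
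Patakfalvi \cite{CP} showed how stability thresholds control nefness in such
arguments. What we add is to apply these methods on non-proper models whose
special fibers consist of many points of the skeleton, and to restrict to the
diagonal. Our local results rely on the valuatively independent bases of Blum and
Liu \cite{BL}. The link between the slopes of such a basis and Okounkov bodies,
which we use in Section \ref{ss-slopes}, appears in the work of Li \cite{li}.

\subsection{Further questions}
The best possible statement would be an inequality $\sum_s\nu_s^{1/n}\leq c'_nh$
with a constant that only depends on $n$. We do not prove this for $n\geq3$. By
Theorem \ref{thm-main}, it would be enough to find on every Calabi-Yau $n$-fold
an ample line bundle $L$ such that $\alpha(L)^n(L^n)$ is bounded below in terms
of $n$. We also note that Theorem \ref{thm-global} applies to skeleta of any
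dimension, but that we only compare the moment with the $n$-dimensional volume.

\subsection{Structure of the paper}
The moment is defined in Section \ref{sec-moment} and compared with the volume in
Section \ref{sec-local}. Section \ref{sec-pos} adapts the semipositivity theorem
to non-proper models. The global inequality is proved in Section
\ref{sec-global}, and Section \ref{sec-szpiro} contains the applications.

\subsection{Notation}
\sss A Calabi-Yau variety over a field is a smooth, projective, geometrically
connected variety of dimension $n\geq1$ with trivial canonical bundle. A
semistable model, over a curve or a discrete valuation ring, is a regular flat
projective model whose closed fibers are reduced divisors with strict normal
crossings. Such models exist after a finite base change \cite{KKMS}.

\sss We write $L^m$ for a tensor power of a line bundle $L$, and $(L^n)$ for its
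top self-intersection number. When $m$ is understood, $N$ denotes $h^0(X,L^m)$.
The letter $e$ is reserved for the base of the natural logarithm.

\section{The moment of a skeleton}\label{sec-moment}

\subsection{Semistable models}
\sss\label{sss-setup} In Sections \ref{sec-moment} and \ref{sec-local}, we put
$K=\C(\!(t)\!)$ and we denote by $v_K$ its $t$-adic valuation. Let $X$ be a
Calabi-Yau variety over $K$ with a volume form $\omega$, an ample line bundle $L$
and a semistable model $\cX$. We extend $L$ to a line bundle $\cL$ on $\cX$.

A face of the dual complex $\Sk(\cX)$ corresponds to a generic point $\xi$ of an
intersection of $r+1$ components of the special fiber. These components have
local equations $z_0,\ldots,z_r$ at $\xi$ with $z_0\cdots z_r=t$. A point of the
face is a tuple $x=(x_0,\ldots,x_r)$ of non-negative numbers with sum $1$. It
defines the monomial valuation $v_x$ on $K(X)$ with $v_x(z_i)=x_i$, and distinct
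points define distinct valuations. For a section $\sigma$ of $L^m$, we define
$v_x(\sigma)$ by trivializing $\cL$ at $\xi$. If $\sigma\neq0$, then
$x\mapsto v_x(\sigma)$ is continuous, and on each face it is the minimum of
finitely many affine functions with integer coefficients. We refer to
\cite[\S\S2--3]{MN} for these facts.

\sss\label{sss-sk} View $\omega$ as a rational section of the relative canonical
bundle of $\cX$. By \cite[4.5.5]{MN}, the skeleton $\Sk(X)$ is the subcomplex of
$\Sk(\cX)$ spanned by the components of the special fiber along which the order
of $\omega$ is minimal. We denote by $\nu(X)$ the number of its $n$-dimensional
faces. We equip these faces with the measure $dx=dx_1\cdots dx_n$, whose total
mass is $\nu(X)/n!$.

\sss\label{sss-lip} We will use the following case of the equicontinuity theorem
of Boucksom, Favre and Jonsson \cite[Theorem 6.1]{BFJ}; see also
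\cite[\S2]{li}. There is a constant $\Lambda$ such that, for every $m>0$ and
every non-zero $\sigma$ in $H^0(X,L^m)$, the function $x\mapsto v_x(\sigma)/m$ is
$\Lambda$-Lipschitz on every face of $\Sk(\cX)$, for the supremum norm in the
coordinates $x_i$. Since $\Sk(\cX)$ is connected, the oscillation of this
function on $\Sk(\cX)$ is bounded independently of $m$ and $\sigma$.

\subsection{Definition of the moment}

\begin{theorem}[{Blum-Liu \cite[Theorem 1.3]{BL}}]\label{thm-BL}
For every sufficiently divisible $m>0$, the space $H^0(X,L^m)$ has a basis
$\theta_1,\ldots,\theta_N$ such that
$$v_x\Bigl(\sum_i b_i\theta_i\Bigr)=\min_i\{v_K(b_i)+v_x(\theta_i)\}$$
for all $x$ in $\Sk(X)$ and all $b_1,\ldots,b_N$ in $K$.
\end{theorem}

\sss\label{sss-psi} We call this a theta basis. We associate to it the functions
$$\psi_i\colon\Sk(X)\to\R,\quad
x\mapsto\frac1{mN}\sum_{j=1}^Nv_x(\theta_j/\theta_i)$$
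and the number
$$I_m=\frac1N\sum_{i=1}^N\ \max_{\Sk(X)}\psi_i.$$
We have $\sum_i\psi_i=0$, so that $I_m\geq0$. For the same reason $I_m$ is at
most the average oscillation of the $\psi_i$, which is bounded by
\eqref{sss-lip}. The number $I_m$ does not change if we add constants to the
functions $v_x(\theta_i)$. Up to such constants and reordering, these functions
do not depend on the theta basis \cite[\S1.1]{BL}.

\begin{definition}
The moment of $\Sk(X)$ with respect to $L$ is
$$I(X,L)=\liminf_{j\to\infty}I_{j!}.$$
\end{definition}

Whenever theta bases are involved, it is understood that $m$ is a large
factorial.

\section{A lower bound for the moment}\label{sec-local}

\subsection{Slopes at generic points}\label{ss-slopes}
\sss We say that a point $x$ of an $n$-dimensional face of $\Sk(X)$ is generic if
$1,x_1,\ldots,x_n$ are linearly independent over $\Q$. Almost all points are
generic. At such a point, distinct monomials in $z_0,\ldots,z_n$ have distinct
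values. Thus the residue field of $v_x$ is $\C$, and its value group is
$\Z\oplus\Z x_1\oplus\cdots\oplus\Z x_n$. If $\sigma$ is a non-zero section of
$L^m$, or a non-zero rational function, we define its slope
$\beta_x(\sigma)\in\Z^n$ by
$$v_x(\sigma)\equiv\beta_x(\sigma)\cdot(x_1,\ldots,x_n)\mod\Z.$$
The function $y\mapsto v_y(\sigma)$ is affine near $x$, with gradient
$\beta_x(\sigma)$. We put $V=(L^n)/n!$.

\begin{lemma}\label{lem-okounkov}
Let $x$ be a generic point. As $m\to\infty$, the probability measures
$$\frac1N\sum_{i=1}^N\delta_{\beta_x(\theta_i)/m}$$
are supported in a fixed compact set, and converge weakly to the uniform measure
on a convex body of volume $V$.
\end{lemma}
\begin{proof}
For every $m>0$, let $\Gamma_m\subset\Z^n$ be the set of slopes of non-zero
sections of $L^m$. The union of the sets $\{m\}\times\Gamma_m$ is a semigroup. It
generates the group $\Z^{n+1}$, because every rational function is a quotient of
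two sections of $L^m$ for all large $m$. The sets $\Gamma_m/m$ are uniformly
bounded by \eqref{sss-lip}. For a semigroup with these properties, the measures
$m^{-n}\sum_{\beta\in\Gamma_m}\delta_{\beta/m}$ converge weakly to the Lebesgue
measure on a convex body; see \cite[\S1]{boucksom} or \cite{KK}.

Since $N/m^n$ tends to $V$, it only remains to check that
$i\mapsto\beta_x(\theta_i)$ is a bijection onto $\Gamma_m$. Surjectivity is clear
from Theorem \ref{thm-BL}. Suppose that $\theta_i$ and $\theta_j$ have the same
slope. Then $v_x(\theta_i/\theta_j)$ is an integer. As the residue field of $v_x$
is $\C$, there is an element $b$ of $K$ with
$v_x(\theta_i-b\theta_j)>v_x(\theta_i)$. This forces $i=j$.
\end{proof}

\subsection{A degree bound}
\sss Let $\sigma_0,\ldots,\sigma_n$ be non-zero sections of $L^m$. We consider
the piecewise affine map
$$\Phi\colon\Sk(X)\to\R^n,\quad
x\mapsto\frac1m\bigl(v_x(\sigma_1/\sigma_0),\ldots,v_x(\sigma_n/\sigma_0)\bigr),$$
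and we denote by $J(x)$ its Jacobian determinant at a generic point $x$.

\begin{prop}\label{prop-degree}
For every non-negative Borel function $w$ on $\R^n$, we have
$$\int_{\Sk(X)}J(x)^2\,w(\Phi(x))\,dx\leq(L^n)\int_{\R^n}w(y)\,dy.$$
\end{prop}
\begin{proof}
Fix $y$ in $\R^n$, and let $Z_y$ be the set of generic points $x$ with
$\Phi(x)=y$ and $J(x)\neq0$. By the change of variables formula, it is enough to
prove that
$$\sum_{x\in Z_y}|J(x)|\leq(L^n).$$
We may assume that $Z_y$ is non-empty. Put $\phi_j=\sigma_j/\sigma_0$, and let
$x\in Z_y$. The slopes $\beta_x(\phi_j)$ are linearly independent, so the numbers
$1,my_1,\ldots,my_n$ are linearly independent over $\Q$. Hence the non-zero terms
of a polynomial in $\phi_1,\ldots,\phi_n$ over $K$ have distinct values. It
follows that the $\phi_j$ are algebraically independent, and that the restriction
$v$ of $v_x$ to $K(\phi_1,\ldots,\phi_n)$ is determined by $y$. The ramification
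index of $v_x$ over $v$ equals
$$|\det(\beta_x(\phi_1),\ldots,\beta_x(\phi_n))|=m^n|J(x)|.$$
The points of $Z_y$ give distinct extensions of $v$ to $K(X)$. Thus the
fundamental inequality of valuation theory yields
$$m^n\sum_{x\in Z_y}|J(x)|\leq[K(X):K(\phi_1,\ldots,\phi_n)].$$
The right hand side is the degree of a rational map $X\dashrightarrow\mathbb P^n$
defined by sections of the ample line bundle $L^m$. It is therefore at most
$m^n(L^n)$.
\end{proof}

\subsection{Comparison with the volume}

\begin{theorem}\label{thm-local}
We have
$$\bigl(\nu(X)\,(L^n)\bigr)^{1/n}\leq c_n\,I(X,L),\qquad
c_n=2\pi e^2\Bigl(1+\frac3n\Bigr)(n!)^{2/n}.$$
\end{theorem}
\begin{proof}
We write $I=I(X,L)$, and we let $m$ run through a sequence along which $I_m$
tends to $I$. Fix a real number $T>0$. We put
$$u_i=\max_{\Sk(X)}\psi_i-\psi_i,\qquad w_i=\exp(-u_i/T).$$
The functions $u_i$ are non-negative, and their average over $i$ is equal to
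$I_m$ at every point. By Jensen's inequality,
\begin{equation}\label{eq-jensen}
0<w_i\leq1,\qquad\frac1N\sum_{i=1}^Nw_i\geq\exp(-I_m/T).
\end{equation}

For $y$ in $\R^n$, we set $y_0=0$ and
$$w(y)=\exp\Bigl(-\frac1T\sum_{j=0}^n\bigl(y_j-\min_{0\leq l\leq n}y_l\bigr)\Bigr).$$
The integral of $w$ over the cone where the minimum is reached at a given index
is $T^n$, so that $\int w=(n+1)T^n$. Now let $\mathbf i=(i_0,\ldots,i_n)$ be any
tuple in $\{1,\ldots,N\}^{n+1}$. Up to a translation, the map $\Phi$ associated
to $\theta_{i_0},\ldots,\theta_{i_n}$ is
$(u_{i_1}-u_{i_0},\ldots,u_{i_n}-u_{i_0})$. The value of $w$ at this vector is at
least $w_{i_0}\cdots w_{i_n}$, because the $u_i$ are non-negative. If
$J_{\mathbf i}$ denotes the Jacobian, Proposition \ref{prop-degree} gives
\begin{equation}\label{eq-tuple}
\int_{\Sk(X)}J_{\mathbf i}^2\,w_{i_0}\cdots w_{i_n}\,dx\leq(n+1)!\,V\,T^n.
\end{equation}

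At a generic point $x$, let $b_i(x)$ be the column vector
$(1,\beta_x(\theta_i)/m)$ in $\R^{n+1}$. Then
$J_{\mathbf i}=\det(b_{i_0},\ldots,b_{i_n})$. By the Cauchy-Binet formula, the
average over $\mathbf i$ of the integrand in \eqref{eq-tuple} equals
$(n+1)!\det M_m(x)$, where
$$M_m(x)=\frac1N\sum_{i=1}^Nw_i(x)\,b_i(x)\,b_i(x)^{\mathsf T}.$$
Consequently,
\begin{equation}\label{eq-upper}
\int_{\Sk(X)}\det M_m(x)\,dx\leq V\,T^n.
\end{equation}

Next, we bound the integrand from below. Fix a generic point $x$. The entries of
$M_m(x)$ are the moments of order at most two of the measure
$N^{-1}\sum_iw_i(x)\delta_{\beta_x(\theta_i)/m}$. Let $\eta$ be the weak limit of
any convergent subsequence of these measures. By \eqref{eq-jensen} and Lemma
\ref{lem-okounkov}, it has a density bounded by $1/V$, and its mass $A$ is at
least $\exp(-I/T)$. Along the subsequence, $\det M_m(x)$ tends to
$A^{n+1}\det Q$, where $Q$ is the covariance matrix of the probability measure
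$\eta/A$. The differential entropy of $\eta/A$ is at least $\ln(AV)$ by the bound
on its density. It is at most $\frac12\ln((2\pi e)^n\det Q)$, the entropy of the
Gaussian measure with covariance $Q$. Hence $\det Q\geq(2\pi e)^{-n}(AV)^2$, and
$$\liminf_m\ \det M_m(x)\geq(2\pi e)^{-n}\,V^2\exp(-(n+3)I/T).$$
Combining this with \eqref{eq-upper} and Fatou's lemma, we find
$$\frac{\nu(X)\,V}{n!}\leq(2\pi e\,T)^n\exp((n+3)I/T)$$
for every $T>0$. If $I>0$ we take $T=(n+3)I/n$, and if $I=0$ we let $T$ tend to
zero. In both cases we obtain the stated inequality.
\end{proof}

\section{Positivity on open models}\label{sec-pos}

\subsection{Some reminders on vector bundles}
\sss\label{sss-slopes} Let $B$ be a smooth projective connected complex curve.
For a non-zero vector bundle $\cE$ on $B$, we denote by $\mu_{\min}(\cE)$ the
smallest slope of a non-zero quotient bundle. We will use the following standard
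properties \cite[\S6.4]{lazarsfeld}. The bundle $\cE$ is nef if and only if
$\mu_{\min}(\cE)\geq0$, and it is globally generated if $\mu_{\min}(\cE)$ is at
least twice the genus of $B$. The invariant $\mu_{\min}$ is additive on tensor
products. If $\cE\to\cE'$ is generically surjective, then
$\mu_{\min}(\cE')\geq\mu_{\min}(\cE)$.

\sss Let $Y$ be a smooth, projective, geometrically connected variety over
$\C(B)$. An open model of $Y$ is a smooth, surjective, quasi-projective morphism
$p\colon\cY\to B$ with generic fiber $Y$. If $\cM$ is a line bundle on $\cY$,
then $p_*\cM$ is a vector bundle with generic fiber $H^0(Y,\cM|_Y)$. Indeed, $p$
is proper over a dense open subset of $B$. At each remaining point, the
components of the fiber define a norm on the finite dimensional space of sections
over the completed local field, and the completed stalk of $p_*\cM$ is the unit
ball of this norm.

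\subsection{Semipositivity}
\sss\label{sss-fujita} We recall the semipositivity theorem of Fujita, Kawamata
and Viehweg \cite[Proposition 2.43]{viehweg}. Let $\overline p\colon
\overline{\cY}\to B$ be a surjective morphism from a smooth projective variety.
Let $P$ be a divisor on $\overline{\cY}$ that is $\Q$-linearly equivalent to a
$\Q$-divisor with strict normal crossings and with coefficients in $[0,1[$. Then
$\overline p_*\,\omega_{\overline{\cY}/B}(P)$ is nef.

\begin{lemma}\label{lem-nef}
Let $p\colon\cY\to B$ be an open model of $Y$. Let $H$ be a divisor on $\cY$ that
is $\Q$-linearly equivalent to an effective $\Q$-divisor $\Delta$ such that
$(Y,\Delta|_Y)$ is klt. Then $p_*\,\omega_{\cY/B}(H)$ is nef.
\end{lemma}
\begin{proof}
Write $\Delta=H+\frac1r\mathrm{div}(\phi)$ for a rational function $\phi$. Choose
a log resolution $\tau\colon\cY'\to\cY$ of $\Delta$ and a smooth projective
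compactification $\overline p\colon\overline{\cY}\to B$ of $\cY'$, such that the
boundary and the closure of $\tau^*\Delta$ together have strict normal crossings.
Let $\overline H$ be the closure of $\tau^*H$ and put
$\overline\Delta=\overline H+\frac1r\mathrm{div}(\phi)$. The divisor
$P=\overline H-\lfloor\overline\Delta\rfloor$ is $\Q$-linearly equivalent to the
fractional part of $\overline\Delta$, so that \eqref{sss-fujita} applies to it.
Since $\overline\Delta|_{\cY'}=\tau^*\Delta$ is effective and
$\tau_*\omega_{\cY'}=\omega_{\cY}$, restriction to $\cY'$ defines a map
$$\overline p_*\,\omega_{\overline{\cY}/B}(P)\to p_*\,\omega_{\cY/B}(H).$$
It is an isomorphism at the generic point of $B$, because the multiplier ideal of
$\Delta|_Y$ is trivial. Thus the target is nef.
\end{proof}

\begin{prop}\label{prop-viehweg}
Let $p\colon\cY\to B$ be an open model of $Y$ such that $\omega_{\cY/B}$ is the
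pullback of a line bundle of degree $\ell$ on $B$. Let $\cD$ be an effective
divisor on $\cY$, put $\cM=\cO(\cD)$, and let $c>0$ be a rational number such
that $(Y,c\cD|_Y)$ is klt. Then
$$\mu_{\min}(p_*\cM^q)\geq-\frac{q(\ell+1)}c$$
for every integer $q>c$ such that $\cM^q|_Y$ is globally generated.
\end{prop}
\begin{proof}
Put $\mu=\mu_{\min}(p_*\cM^q)$. We fix a closed point $b$ of $B$ and a rational
number $\mu'<\mu$. For $r$ large and divisible, the bundle
$\mathrm{Sym}^r(p_*\cM^q)\otimes\cO(-r\mu'b)$ is globally generated. Its sections
define a linear system in the class $r(q\cD-\mu'\cY_b)$ without base points on
$Y$. Let $G$ be a general member. Write $(1-c/q)\mu'=j+\varepsilon$ with $j\in\Z$
and $0\leq\varepsilon<1$. Then
$$\Delta=c\cD+\frac{1-c/q}r\,G+\varepsilon\cY_b$$
is effective and $\Q$-linearly equivalent to $q\cD-j\cY_b$, and $(Y,\Delta|_Y)$
is klt by Bertini's theorem. Lemma \ref{lem-nef} tells us that $\mu+\ell-j\geq0$.
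Hence $\mu+\ell+1\geq(1-c/q)\mu'$. Letting $\mu'$ tend to $\mu$, we get
$c\mu/q\geq-(\ell+1)$.
\end{proof}

\section{The moments are bounded by the height}\label{sec-global}

\subsection{Statement of the inequality}
\sss\label{sss-global} Let $C$ be a smooth projective connected complex curve
with function field $F$. Let $X$ be a Calabi-Yau variety over $F$ with a volume
form $\omega$, an ample line bundle $L$ and a semistable model
$f\colon\cX\to C$. We extend $L$ to a line bundle $\cL$ on $\cX$. For a closed
point $s$ of $C$, we denote by $K_s$ the completion of $F$ at $s$, and by $X_s$
the base change of $X$ to $K_s$. Let $S$ be the finite set of points over which
$f$ is not smooth. If $s\notin S$, then $\Sk(X_s)$ is a point and $I(X_s,L)=0$.

Let $h_s$ be the minimal order of $\omega$, as a section of $\omega_{\cX/C}$,
along a component of the fiber $\cX_s$. The height of $X$ is
$$h(X)=\sum_sh_s=\deg f_*\omega_{\cX/C}.$$
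It is non-negative by \eqref{sss-fujita}. In terms of the weight function of
\cite{MN}, the number $h_s+1$ is the minimal weight of $\omega$ on $X_s$.

\sss\label{sss-gibbs} If $\sigma_1,\ldots,\sigma_N$ is a basis of $H^0(X,L^m)$,
then $\det(\sigma_i(y_j))$ is a non-zero section of $(L^m)^{\boxtimes N}$ on
$X^N$. We denote its divisor by $D_m$. Following Berman \cite{berman}, we put
$$\gamma_m=m\cdot\lct(X^N,D_m),\qquad\gamma(L)=\liminf_{m\to\infty}\gamma_m.$$
Let $\alpha(L)>0$ be the infimum of the log canonical thresholds of the effective
$\Q$-divisors on $X_{\overline F}$ that are $\Q$-linearly equivalent to $L$. The
log canonical threshold of a complete linear system does not change under
exterior powers $M\mapsto M^{\boxtimes N}$; see \cite[\S5.4]{viehweg} and
\cite[\S8]{KP}. Therefore $\gamma(L)\geq\alpha(L)$.

\begin{theorem}\label{thm-global}
With the notations of \eqref{sss-global}, we have
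$$\sum_{s\in S}I(X_s,L)\leq\frac{h(X)}{\gamma(L)}.$$
\end{theorem}

The proof takes up the rest of this section. We may assume that $S$ is non-empty.

\subsection{An open model built from the skeleta}
\sss We fix an integer $d>0$ and an element $t$ of $F$ with a simple zero at each
point of $S$. Let $\pi\colon C'\to C$ be the cover with function field
$F'=F(u)$, where $u^d=t$. It has degree $d$, and each $s\in S$ has a unique
preimage $s'$, at which $u$ is a uniformizer. We write $S'=\pi^{-1}(S)$. Let
$\Sigma_s$ be the finite set of points of $\Sk(X_s)$ with coordinates in
$\frac1d\Z$, and let $\Sigma$ be the disjoint union of these sets for $s\in S$.

\begin{lemma}\label{lem-divisors}
For every $x$ in $\Sigma_s$, there is a divisorial valuation $\ord_x$ on $F'(X)$
with the following properties.
\begin{enumerate}
\item We have $\ord_x(u)=1$, and the restriction of $\ord_x$ to $F(X)$ is
$d\cdot v_x$.
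\item The order of $\omega$ along the corresponding divisor, as a relative form
over $C'$, is $dh_s$.
\item If $\theta_1,\ldots,\theta_N$ is a theta basis of $H^0(X_s,L^m)$, then
$$\ord_x\Bigl(\sum_ib_i\theta_i\Bigr)=\min_i\{\ord_u(b_i)+d\,v_x(\theta_i)\}$$
for all $b_1,\ldots,b_N$ in $K_s(u)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $W$ be the stratum of $\cX_s$ whose face contains $x=(x_0,\ldots,x_r)$ in its
interior. On a small open neighbourhood $U$ of the generic point of $W$, we
choose \'etale coordinates $z_0,\ldots,z_r,y_1,\ldots,y_{n-r}$ such that
$z_0\cdots z_r=t$ and such that the $z_i$ define $W\cap U$. Consider the
subscheme $U_x$ of $U\times\A^1\times\Gm^{r+1}$ given by
$$z_i=u^{dx_i}w_i\quad(0\leq i\leq r),\qquad w_0\cdots w_r=1.$$
It has \'etale coordinates $u,w_1,\ldots,w_r,y_1,\ldots,y_{n-r}$ and function
field $F'(X)$. The divisor $u=0$ is $(W\cap U)\times\Gm^r$, and we let $\ord_x$
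be its valuation. The same construction applies over the completion of $C'$ at
$s'$.

A monomial $z^\beta$ pulls back to $u^{d\beta\cdot x}w^\beta$. Distinct exponents
$\beta$ with the same value of $\beta\cdot x$ give distinct characters $w^\beta$
of $\Gm^r$, so the leading terms of an expansion in the $z_i$ cannot cancel. This
proves (1).

Since $x$ lies in $\Sk(X_s)$, at the generic point of $W$ the form $\omega$ is a
unit times
$$t^{h_s}\,\frac{\mathrm dz_1}{z_1}\wedge\cdots\wedge\frac{\mathrm dz_r}{z_r}
\wedge\mathrm dy_1\wedge\cdots\wedge\mathrm dy_{n-r}.$$
Relative to $C'$ we have $\mathrm dz_i/z_i=\mathrm dw_i/w_i$, which proves (2).

A $d$-th root of unity $\zeta$ acts on $U_x$ by $u\mapsto\zeta u$ and
$w_i\mapsto\zeta^{-dx_i}w_i$. Thus $\ord_x$ is Galois invariant, and the
projections onto the eigenspaces of the Galois action do not decrease it. This
means that
$$\ord_x\Bigl(\sum_{j=0}^{d-1}u^j\sigma_j\Bigr)=\min_j\{j+d\,v_x(\sigma_j)\}$$
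for all $\sigma_j$ in $H^0(X_s,L^m)$. Now (3) follows from Theorem \ref{thm-BL}.
\end{proof}

\sss\label{sss-U} We choose a projective resolution of $\cX\times_CC'$ that is an
isomorphism over $C'\smallsetminus S'$ and on which all the valuations $\ord_x$,
for $x\in\Sigma$, are centered at divisors. We remove the other components of the
fibers over $S'$, and the points where the map to $C'$ is not smooth. By Lemma
\ref{lem-divisors}(1), the result is an open model $p\colon\cU\to C'$ of $X_{F'}$
whose fiber over $s'$ is a disjoint union of prime divisors $E_x$, indexed by
$\Sigma_s$. By Lemma \ref{lem-divisors}(2), the bundle $\omega_{\cU/C'}$ is the
pullback of a line bundle of degree $d\,h(X)$ on $C'$. We denote the pullback of
$\cL$ to $\cU$ again by $\cL$.

\subsection{Minimal slopes}
\sss For $a=(a_x)$ in $\R^\Sigma$ and any integer $m\gg0$, we define
$$\cE_m(a)=p_*\Bigl(\cL^m\bigl(-\textstyle\sum_x\lceil ma_x\rceil E_x\bigr)\Bigr),
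\qquad\rho_m(a)=\dfrac{\mu_{\min}(\cE_m(a))}m.$$
For each $s\in S$ and each large factorial $m$, we fix a theta basis
$\theta_{s,1},\ldots,\theta_{s,N}$ of $H^0(X_s,L^m)$. We scale its elements by
powers of $t$ so that they have value zero at some fixed vertex of $\Sk(X_s)$. By
\eqref{sss-lip}, there is then an integer $\Lambda'$, independent of $m$, such
that
\begin{equation}\label{eq-bounded}
|v_x(\theta_{s,i})|\leq\Lambda'm
\end{equation}
on the whole dual complex of $\cX_s$. By Lemma \ref{lem-divisors}(3), the
completed stalk of $\cE_m(a)$ at $s'$ has the basis
\begin{equation}\label{eq-basis}
u^{k_{s,i}}\theta_{s,i}\quad(1\leq i\leq N),\qquad
k_{s,i}=\max_{x\in\Sigma_s}\,\lceil ma_x-\ord_x(\theta_{s,i})\rceil.
\end{equation}

\begin{lemma}\label{lem-rho}
The functions $\rho_m$ converge to a function $\rho\colon\R^\Sigma\to\R$,
uniformly on bounded sets.
\end{lemma}
\begin{proof}
The multiplication map $\cE_m(a)\otimes\cE_{m'}(a)\to\cE_{m+m'}(a)$ is
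generically surjective when $m$ and $m'$ are large, since $L$ is ample. Thus
$m\rho_m(a)$ is eventually superadditive by \eqref{sss-slopes}, and $\rho_m(a)$
has a limit in $\R\cup\{+\infty\}$. We also have
$\cE_m(a)(-jS')\subset\cE_m(a')$ for $j=\lceil m\|a-a'\|_\infty\rceil$, whence
$$|\rho_m(a)-\rho_m(a')|\leq|S|\cdot(\|a-a'\|_\infty+1/m).$$
So it suffices to show that $\rho_m(0)$ is bounded above when $m$ runs through
the factorials. For $a=0$, the exponents in \eqref{eq-basis} are non-negative by
our normalization. Hence \eqref{eq-bounded} implies that $\cE_m(0)$ is contained
in $\pi^*(f_*\cL^m\otimes\cO(\Lambda'mS))$. The slope of $f_*\cL^m$ is at most a
constant times $m$, by the Riemann-Roch theorem on $C$ and the estimate
$h^0(\cX,\cL^m)=O(m^{n+1})$. The result follows.
\end{proof}

\subsection{Restriction to the diagonal}
\begin{proof}[Proof of Theorem \ref{thm-global}]
Let $m$ be a large factorial. We denote by $\psi_{s,i}$ and $I_{s,m}$ the
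functions and the number from \eqref{sss-psi} associated to $X_s$. We define a
point $a=a^{(m)}$ of $\R^\Sigma$ by
$$a_x=\frac1{mN}\sum_{i=1}^N\ord_x(\theta_{s,i})\qquad(x\in\Sigma_s).$$
By \eqref{eq-bounded}, it stays in a bounded set as $m$ varies. For this choice,
we have $ma_x-\ord_x(\theta_{s,i})=dm\,\psi_{s,i}(x)$. The functions $\psi_{s,i}$
are $2\Lambda$-Lipschitz on faces, for a constant $\Lambda$ as in
\eqref{sss-lip}, and every point of a face of $\Sk(X_s)$ lies within distance
$1/d$ of a point of $\Sigma_s$ on that face. Thus the exponents in
\eqref{eq-basis} satisfy
\begin{equation}\label{eq-kappa}
\kappa_s:=\sum_{i=1}^Nk_{s,i}\geq mN\,(d\,I_{s,m}-2\Lambda).
\end{equation}

Take the $N$-th fiber power of $\cU$ over $C'$, and remove all the components
$E_{x_1}\times\cdots\times E_{x_N}$ of the fibers over $S'$ for which the points
$x_j$ are not all equal. This gives an open model $p_N\colon\cY\to C'$ of
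$X_{F'}^N$ that contains $\cU$ as its small diagonal. By \eqref{sss-U}, its
relative canonical bundle is the pullback of a line bundle of degree
$Nd\,h(X)$.

Put $\cE=\cE_m(a)$. The determinant in \eqref{sss-gibbs} is a rational section of
$(\cL^m)^{\boxtimes N}\otimes p_N^*(\det\cE)^{-1}$, regular over
$C'\smallsetminus S'$. Over $s'$ we can compute it in the basis \eqref{eq-basis}.
Every term in the expansion of the determinant then has order
$$\sum_{i=1}^N\bigl(k_{s,i}+\ord_x(\theta_{s,i})\bigr)=\kappa_s+mNa_x$$
along $E_x^N$. Therefore the determinant is a regular section of
$$\cM=(\cL^m)^{\boxtimes N}\Bigl(-\sum_{x\in\Sigma}mNa_xE_x^N\Bigr)\otimes
p_N^*\mathcal P^{-1},\qquad
\mathcal P=(\det\cE)\Bigl(\sum_{s\in S}\kappa_ss'\Bigr).$$
Its divisor restricts to $D_m$ on the generic fiber. Applying Proposition
\ref{prop-viehweg} and letting $c$ increase to $\gamma_m/m$, we get
$$\mu_{\min}(p_{N*}\cM^q)\geq-\frac{qm\,(Nd\,h(X)+1)}{\gamma_m}$$
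for all large $q$.

Restriction to the diagonal defines a map
$$p_{N*}\cM^q\to\cE_{qmN}(a)\otimes\mathcal P^{-q}.$$
It is generically surjective for large $q$, because $\cM$ is ample on the generic
fiber. So the same lower bound holds for the minimal slope of the target. We
divide by $qmN$ and let $q$ tend to infinity, and we find
$$\rho(a)-\frac{\deg\cE}{mN}-\sum_{s\in S}\frac{\kappa_s}{mN}\geq
-\frac{d\,h(X)+1/N}{\gamma_m}.$$
Since $\deg\cE/(mN)\geq\rho_m(a)$, it now follows from \eqref{eq-kappa} that
$$d\sum_{s\in S}I_{s,m}\leq\frac{d\,h(X)+1/N}{\gamma_m}+2\Lambda|S|
+\rho(a^{(m)})-\rho_m(a^{(m)}).$$
By Lemma \ref{lem-rho}, the difference of the last two terms tends to zero as
$m\to\infty$. Hence
$$\sum_{s\in S}I(X_s,L)\leq\frac{h(X)}{\gamma(L)}+\frac{2\Lambda|S|}d.$$
The constant $\Lambda$ does not depend on $d$, and $d$ was arbitrary.
\end{proof}

\begin{example}\label{ex-ell}
Theorem \ref{thm-global} is an equality when $X$ is an elliptic curve and $L$ is
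the line bundle of the origin. In this case $N=m$, and $D_m$ is the sum of the
diagonals $y_i=y_j$ and the divisor $y_1+\cdots+y_m=0$, which is transversal to
all their intersections. Thus $\lct(X^m,D_m)=2/m$ for $m\geq2$, and
$\gamma(L)=2$.

For $s\in S$, the curve $X_s$ is a Tate curve $\Gm/q^\Z$, where $q$ has valuation
$\nu=\nu(X_s)$, and its skeleton is $\R/\nu\Z$. The series
$$\theta_j=\sum_{k\in\Z}(-1)^{mk}q^{jk+mk(k-1)/2}z^{j+mk}\qquad(0\leq j<m)$$
involve disjoint sets of monomials, so they form a theta basis. Up to the sum of
a function of $j$ and a function of $x$, we have
$$\frac{v_x(\theta_j)}m=\frac\nu2\,
\mathrm{dist}\Bigl(\frac x\nu+\frac jm-\frac12,\ \Z\Bigr)^2.$$
The right hand side has minimum zero in $x$, and its average over $j$ tends to
$\nu/24$, uniformly in $x$. Hence $I(X_s,L)=\nu/24$, and equality in Theorem
\ref{thm-global} is Kodaira's formula $\sum_s\nu(X_s)=12h(X)$.
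\end{example}

\section{The Szpiro inequality}\label{sec-szpiro}

\subsection{Calabi-Yau varieties of arbitrary dimension}

\begin{theorem}\label{thm-main}
We keep the notations of \eqref{sss-global}, and we denote by $g$ the genus of
$C$. Then
$$\sum_{s\in S}\nu(X_s)^{1/n}\leq\frac{c_n}{\gamma(L)\,(L^n)^{1/n}}\;h(X).$$
If at least one of the skeleta has dimension $n$, then
$$\sum_{s\in S}\nu(X_s)^{1/n}\leq
\frac{n\,c_n}{2\,\gamma(L)\,(L^n)^{1/n}}\;(2g-2+|S|).$$
In both inequalities, $\gamma(L)$ may be replaced by $\alpha(L)$, and by
$1/(L^n)$ if $L$ is very ample.
\end{theorem}
\begin{proof}
The first inequality is the combination of Theorems \ref{thm-local} and
\ref{thm-global}. If some $\nu(X_s)$ is positive, it shows that $h(X)>0$. The
Arakelov inequality for semistable families \cite{JZ,VZ} then states that the
line bundle $f_*\omega_{\cX/C}$ has degree at most $\frac n2(2g-2+|S|)$. This
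gives the second inequality. We have seen in \eqref{sss-gibbs} that
$\gamma(L)\geq\alpha(L)$. Finally, on a smooth variety, the log canonical
threshold of an effective divisor is at least the inverse of its maximal
multiplicity. If $L$ is very ample, the multiplicities of an effective
$\Q$-divisor in the class of $L$ are at most $(L^n)$.
\end{proof}

\sss\label{sss-basechange} Let $C'\to C$ be a finite cover of degree $d$. Then
$\cX\times_CC'$ has a crepant toroidal resolution that is a semistable model
\cite{KKMS}. At a point with ramification index $r$, it subdivides each
$n$-dimensional face of the skeleton into $r^n$ faces. Thus both $h(X)$ and
$\sum_s\nu(X_s)^{1/n}$ are multiplied by $d$. In particular, we may allow $L$ to
be defined over $\overline F$ in Theorem \ref{thm-main}. Taking covers that are
totally ramified over $S$, we also see that the exponent $1/n$ cannot be replaced
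by a larger one.

\subsection{$K3$-surfaces}

\begin{lemma}\label{lem-K3}
There is an absolute constant $\varepsilon>0$ such that every projective
$K3$-surface $Y$ over an algebraically closed field of characteristic zero has an
ample line bundle $L$ with $\alpha(L)\,(L^2)^{1/2}\geq\varepsilon$.
\end{lemma}
\begin{proof}
The quantity in the statement is invariant under scaling, so we can work in the
hyperboloid $\mathbb H$ of real classes $L$ in the positive cone with $(L^2)=1$.
Let $\mathcal I$ be the set of primitive integral classes on the boundary of the
positive cone. For $E,E'\in\mathcal I$ and $L\in\mathbb H$, we have
$E\cdot E'\leq2(L\cdot E)(L\cdot E')$. Therefore the open sets
$\{L\cdot E<1/\sqrt2\}$ are pairwise disjoint. They are proper subsets of the
connected space $\mathbb H$, so they do not cover it. We move a point of the
complement into the nef cone by the Weyl group, and then perturb it. In this way
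we find a class $L\in\mathbb H$ on the ray of an ample line bundle such that
$L\cdot E\geq1/2$ for all $E\in\mathcal I$. By the Hodge index theorem, every
non-zero effective divisor with non-negative square then has $L$-degree at least
$1/2$.

Let $0<\eta<1/300$, and let $Z$ be the set of integral curves of $L$-degree less
than $\eta$. These are $(-2)$-curves. Any collection of at most $21$ of them has
a negative definite intersection matrix. Otherwise it would contain two curves
with intersection number at least two, or an affine Dynkin diagram; it would then
support a non-zero effective divisor with non-negative square and coefficients at
most $6$, whose degree is less than $1/2$. Thus $Z$ has at most $19$ elements,
and only finitely many intersection matrices are possible. Let $P$ be the
orthogonal projection onto the span of $Z$, and equip this span with the norm
defined by the opposite of the intersection form. We can fix $\eta$,
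independently of $Y$, such that $\|P(L)\|\leq1/2$.

Let $\Gamma$ be an integral curve. We have $(\Gamma^2)\geq-2$, and $L-P(L)$ has
square at least one. Applying the Hodge index theorem to $\Gamma-P(\Gamma)$ and
$L-P(L)$, we get
$$\|P(\Gamma)\|^2-2\leq\Bigl(L\cdot\Gamma+\frac12\|P(\Gamma)\|\Bigr)^2,$$
so that $\|P(\Gamma)\|\leq3+2L\cdot\Gamma$. If $\Gamma$ has multiplicity $k$ at
some point, then $k(k-1)\leq(\Gamma^2)+2\leq(L\cdot\Gamma)^2+2$ by adjunction, so
that $k\leq3+L\cdot\Gamma$. When $\Gamma\notin Z$, both $\|P(\Gamma)\|$ and $k$
are therefore at most $(2+3/\eta)\,L\cdot\Gamma$.

Now let $D$ be an effective real divisor in the class $L$, and write $D=D_1+D_2$,
where $D_1$ consists of the components that belong to $Z$. Since
$L\cdot D_2\leq1$, the multiplicities of $D_2$ and the norm of $P(D_2)$ are at
most $2+3/\eta$. Hence $D_1=P(L)-P(D_2)$ has bounded norm, and thus bounded
coefficients. So the multiplicities of $D$ are bounded by an absolute constant,
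and its log canonical threshold is bounded from below.
\end{proof}

\begin{theorem}\label{thm-K3}
There is an absolute constant $c$ with the following property. Let $X$ be a
$K3$-surface over the function field of a smooth projective complex curve $C$ of
genus $g$, with a semistable model that is smooth outside a finite set $S$. If at
least one of the skeleta $\Sk(X_s)$ has dimension two, then
$$\sum_{s\in S}\sqrt{\nu(X_s)}\leq c\,h(X)\leq c\,(2g-2+|S|).$$
\end{theorem}
\begin{proof}
Apply Theorem \ref{thm-main} and \eqref{sss-basechange} to the line bundle on
$X_{\overline F}$ given by Lemma \ref{lem-K3}. We can take $c=c_2/\varepsilon$.
\end{proof}

\sss If the canonical bundle of the model is trivial along the fiber over $s$,
then $\nu(X_s)$ is the number of triple points of that fiber. Thus the number of
triple points of such a fiber is at most a constant times the square of
$2g-2+|S|$, uniformly over all degrees and Picard lattices.

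\end{document}
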